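\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\title{\bf Rate of curvature decay for the\\ K\"ahler--Ricci flow from rough initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a compact K\"ahler surface, we show that the K\"ahler--Ricci flow from any current with bounded potential, or with cusp singularities, has curvature bounded by a power of $1/t$. In contrast, the classical bound $e^{C/t}$ for bounded potentials is attained on every compact K\"ahler manifold of dimension at least three. The main tool is an interior curvature estimate that is polylogarithmic in the ellipticity of the flow.
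\end{abstract}

\section{Introduction}

Let $(X,\om)$ be a compact K\"ahler manifold of complex dimension $n$, and let $\om_t$, $t\in(0,T)$, be a smooth solution of the K\"ahler--Ricci flow
\begin{equation}\label{krf}
\partial_t\om_t=-\Ric(\om_t).
\end{equation}
When the flow emerges from a singular object, one would like to know how large its curvature can be as $t\downarrow0$. Scaling suggests the rate $1/t$, and this is correct for flows that resolve suitable conical singularities, as in \cite{CHL}. It is not correct in general. For $n=1$, Topping \cite{Top} found a flow that caps off and contracts a hyperbolic cusp, and Topping and Yin \cite{TY} proved that in the model case its curvature is of order $t^{-2}$. The conformal factor of this flow is as large as $e^{c/t}$, so parabolic regularity theory gives only an exponential bound. The point of \cite{TY} is that the curvature is governed by the \emph{logarithm} of the conformal factor.

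In this paper we determine the dimensions in which that phenomenon holds for general initial data. By work of Song--Tian \cite{ST2}, Sz\'ekelyhidi--Tosatti \cite{SzT}, Guedj--Zeriahi \cite{GZ} and others, a smooth flow emerges from each positive current $\om+\ddb\vph_0$ with zero Lelong numbers. It is unique by a theorem of Di Nezza--Lu \cite{DL}, and we call it the flow from the $\om$-plurisubharmonic ($\om$-psh) function $\vph_0$. (For the cusps created by positive Lelong numbers, see \cite{DGL}.) If $\vph_0$ is bounded, then $e^{-C/t}\om\le\om_t\le e^{C/t}\om$ by \cite{GZ}, and the interior estimates of Sherman--Weinkove \cite{SW} give
\begin{equation}\label{old}
|\Rm|\le e^{C/t}.
\end{equation}
To our knowledge, no better general bound for the curvature tensor has been available when $n\geq2$. Our main result replaces \eqref{old} by a polynomial bound on K\"ahler surfaces.

We say that $\vph_0$ has \emph{at worst cusp singularities} if $\vph_0\ge-b\log(-\psi)-b$ for some $b>0$ and some $\om$-psh function $\psi\le-1$. This covers the potential of a hyperbolic cusp, and potentials with Poincar\'e-type $\log\log$ poles along any divisor.

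\begin{thm}\label{mainthm}
There is a universal constant $A$ with the following property. Let $n=2$, and let $\om_t$ be the flow from an $\om$-psh function $\vph_0$. Then for all small $t>0$, with $C$ independent of $t$,
\begin{enumerate}
\item[(a)] $|\Rm|\le C\,t^{-1-A}$ if $\vph_0$ is bounded;
\item[(b)] $|\Rm|\le C\,|\log t|^A\,t^{-1}$ if $\vph_0$ is H\"older continuous;
\item[(c)] $|\Rm|\le t^{-C}$ if $\vph_0$ has at worst cusp singularities.
\end{enumerate}
\end{thm}

No symmetry, curvature sign or noncollapsing is assumed. The restriction on the dimension is necessary: on every manifold of higher dimension, \eqref{old} is sharp.

\begin{thm}\label{highthm}
Let $(X,\om)$ be any compact K\"ahler manifold of dimension $n\ge3$. There are a bounded $\om$-psh function $\vph_0$ and times $t_j\downarrow0$ such that the flow from $\vph_0$ satisfies
$$\max_X|\Rm|(t_j)\ge e^{c/t_j},\qquad c=c(n)>0.$$
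For each $k$, there is also a H\"older continuous $\vph_0$ for which $\max_X|\Rm|(t_j)\ge t_j^{-k}$ along a sequence $t_j\downarrow0$.
\end{thm}

The scalar curvature $R$ does not see this change of behaviour, and its sharp rate is much easier to find.

\begin{prop}\label{scalarprop}
In every dimension, for small $t>0$, we have $|R|\le Ct^{-3}$ if $\vph_0$ is bounded, and $|R|\le C|\log t|^2t^{-1}$ if $\vph_0$ is H\"older continuous. In every dimension there are examples attaining each rate along a sequence $t_j\downarrow0$.
\end{prop}

When $n=1$ this controls the whole curvature. Thus polynomial curvature decay holds for all bounded potentials on $X$ if and only if $n\le2$.

All of our upper bounds come from the following local estimate. Here $B_r\subset\C^n$ is the Euclidean ball of radius $r$ about the origin, and $\om_E$ is the Euclidean form.

\begin{thm}\label{localthm}
Let $\om_t$ be a smooth solution of \eqref{krf} on $B_1\times[0,1]$ such that
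$$\om_E\le\om_t\le e^S\om_E$$
for some $S\ge1$. Then $|R|(0,1)\le C(n)S^2$. If $n=2$, then
$$|\Rm|(0,1)\le CS^A$$
for universal constants $C$ and $A$.
\end{thm}

Calabi's third order estimate gives $|\Rm|\le Ce^{CS}$ in this situation \cite{SW}. Our proof is different, and is partly topological. Once $R$ is controlled, a point of much larger curvature has a large neighbourhood on which the metric can be perturbed to a Ricci-flat one. In $\C^2$, Taub--NUT metrics show that such a metric need not be flat \cite{LeB}, and it may be highly collapsed. We show that its volume ratio must fall by a definite factor across each fixed range of scales above the curvature scale. Otherwise $\R^4$ would contain a spherical space form with large fundamental group, or a sphere of self-intersection $-2$. On the other hand, the presence of holomorphic coordinates keeps the volume ratio above $c/S^2$. Hence the neighbourhood spans only $O(\log S)$ dyadic scales.

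Section \ref{sec:flow} reduces the upper bounds to Theorem \ref{localthm}. Section \ref{sec:elliptic} treats Ricci-flat metrics, and Section \ref{sec:local} proves Theorem \ref{localthm}. The examples are built in Section \ref{sec:lower}.

We do not obtain the optimal value of $A$, which here comes from a compactness argument. Proposition \ref{scalarprop} shows that $A\ge2$. Likewise, the exponent in Theorem \ref{mainthm}(c) depends on the data and is not claimed to be sharp.

\section{The flow from rough initial data}\label{sec:flow}

\subsection{Notation and known facts}

We identify a K\"ahler form $ig_{j\bar k}dz^j\wedge d\bar z^k$ with a Riemannian metric $g$, so that $\om_E$ corresponds to the Euclidean metric $g_E$. Along a flow, $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$ and $\Box=\partial_t-\Delta$, and norms are computed with $g^{j\bar k}$. In Section \ref{sec:elliptic} and Appendix \ref{app:energy} we use the Riemannian Laplacian and norms, which differ from these by fixed factors. Constants $c,C>0$ may change from line to line.

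Set $\theta_t=\om-t\Ric(\om)$, and consider only times $t<1/2$ so small that $\om/2\le\theta_t\le2\om$. The flow is $\om_t=\theta_t+\ddb\vph_t$, where
\begin{equation}\label{cma}
\dot\vph_t=\log\frac{(\theta_t+\ddb\vph_t)^n}{\om^n}.
\end{equation}
Suppose that $\vph_0$ has zero Lelong numbers. We use the following facts.
\begin{enumerate}
\item[(F1)] If smooth strictly $\om$-psh functions decrease to $\vph_0$, then their flows converge to $\vph_t$, locally smoothly for $t>0$. By the comparison principle, $\inf\vph_s-Ct\le\vph_t\le\sup\vph_s+Ct$ for $0\le s<t$. See \cite{GZ}.
\item[(F2)] $\dot\vph_t\le(\vph_t-\vph_s)/(t-s)+n$ for $0\le s<t$. See \cite[proof of Proposition 3.1]{GZ}.
\item[(F3)] If $\om$-psh functions converge to $\vph_0$ in $L^1$, then their flows converge smoothly to $\om_t$ at each fixed $t>0$. See \cite[Theorem B]{DL}.
\item[(F4)] If a K\"ahler form $\hat\om$ has bisectional curvature at most $B\geq 0$, then $\sigma=\tr_{\om_t}\hat\om$ satisfies $\Box\log\sigma\le B\sigma$. This is the parabolic Schwarz lemma of \cite{ST1}.
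\end{enumerate}

\subsection{Bounds on the metric}

The first lemma is a standard application of (F4).

\begin{lemma}\label{lem:metric}
Let $m=1+\osc\vph_{t/2}$. There is $C=C(X,\om)$ such that for $s\in[3t/4,t]$,
$$\om_s\ge te^{-Cm}\om\qquad\text{and}\qquad\dot\vph_s\le Cm/t.$$
If $\vph_0$ is H\"older continuous, then $\dot\vph_s\le C|\log t|$, with $C$ also depending on $\vph_0$.
\end{lemma}

\begin{proof}
Apply (F4) with $\hat\om=\om$, and consider $H=\log\big((s-t/2)\sigma\big)-2(B+1)\vph_s$ for $s\in(t/2,t]$. We have $\Box\vph=\dot\vph-n+\tr_{\om_s}\theta_s\geq\dot\vph-n+\sigma/2$, while $-\dot\vph\le n\log(\sigma/n)$ by the arithmetic-geometric mean inequality. Therefore
$$\Box H\le\frac1{s-t/2}-\frac\sigma2+C,$$
and $(s-t/2)\sigma\le C$ at a maximum of $H$. By (F1), $\vph$ oscillates by at most $Cm$ on $X\times[t/2,t]$. This proves the first bound, and the second follows from (F2).

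If $\vph_0$ is H\"older continuous, mollification gives a smooth function $\phi$ with $|\phi-\vph_0|\le t$ and $|\ddb\phi|\le Ct^{-C}$. Then $\phi+t+Cs|\log t|$ is an upper barrier for \eqref{cma}. Hence $\vph_s-\vph_0\le Ct|\log t|$ for $s\le t$, and (F2) gives the last claim.
\end{proof}

For cusps we also need the following, which is proved in the appendix.

\begin{lemma}\label{lem:cusp}
If $\vph_0$ has at worst cusp singularities, then $\osc\vph_t\le C|\log t|$ for small $t$.
\end{lemma}

\subsection{Curvature upper bounds, assuming Theorem \ref{localthm}}

Fix finitely many charts, each identified with $B_2$, on which $\om$ is uniformly equivalent to $\om_E$, and such that the balls $B_1$ cover $X$. Let $\lambda=te^{-Cm}\le t/4$, with $C$ large. By Lemma \ref{lem:metric}, in each chart and for $s\in[t-\lambda,t]$,
$$\lambda\om_E\le\om_s\le Ce^{\dot\vph_s}\lambda^{1-n}\om_E.$$
So Theorem \ref{localthm} applies to the flow $\lambda^{-1}\om_{t+\lambda(\tau-1)}$, $\tau\in[0,1]$, on a unit ball around any point, with
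$$S=C+n|\log\lambda|+\sup_{X\times[3t/4,t]}\max\{\dot\vph,0\}.$$
At time $t$ we obtain $|R|\le CS^2/\lambda$, and $|\Rm|\le CS^A/\lambda$ if $n=2$.

If $\vph_0$ is bounded, then $\lambda\ge ct$ and $S\le C/t$. If it is H\"older continuous, then $S\le C|\log t|$. If it has at worst cusp singularities, then $\lambda\ge t^C$ and $S\le C|\log t|/t$ by Lemma \ref{lem:cusp}. This proves Theorem \ref{mainthm} and the upper bounds of Proposition \ref{scalarprop}.

\begin{rmk}
For $n=2$ and any $\vph_0$ with zero Lelong numbers, the same argument gives
$|\Rm|\le Ce^{C\osc\vph_{t/2}}\,t^{-1-A}$ with $C=C(X,\om)$. Combined with Theorem \ref{highthm}, it also shows that for $n\ge3$ no bound $|\Rm|\le e^{o(S)}$ can hold in Theorem \ref{localthm}.
\end{rmk}

\section{Ricci-flat metrics on domains in $\C^2$}\label{sec:elliptic}

Here we prove the stationary form of Theorem \ref{localthm}. Throughout this section, $g$ is a metric on a domain $U\subset\C^2=\R^4$, balls $B(p,r)$ are taken with respect to $g$, and
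$$\Theta(r)=r^{-4}\Vol B(p,r).$$
When $g$ is Ricci-flat, $\Theta$ is nonincreasing as long as $B(p,r)\Subset U$. Constants are universal unless stated otherwise.

\begin{thm}\label{ellthm}
Let $g$ be a K\"ahler metric on $U$ with $\det(g_{j\bar k})$ constant, and let $B(p,r)\Subset U$. Then
$$|\Rm|(p)\le Cr^{-2}\,\Theta(r)^{-A_0}$$
for a universal $A_0$. If moreover $g_E\le g\le e^Sg_E$ with $S\ge1$, then $|\Rm|(p)\le Cr^{-2}S^{2A_0}$.
\end{thm}

\subsection{A lower bound for the volume ratio}

The next lemma needs no curvature hypothesis. It is a form of the Chern--Levine--Nirenberg inequality \cite{CLN} that uses only Lipschitz cut-off functions.

\begin{lemma}\label{lem:volume}
If $g$ is K\"ahler, $g_E\le g\le e^Sg_E$ with $S\ge1$, and $B(p,r)\Subset U$, then $\Theta(r)\ge cS^{-2}$.
\end{lemma}

\begin{proof}
After translating and scaling both the metric and the coordinates, we have $p=0$ and $r=1$. With $\ep=e^{-S/2}/8$, the Euclidean ball $B_\ep$ lies in $B(p,1/4)$, and $B(p,1)\subset B_1$. The plurisubharmonic function $u=\log(1+|z|^2/\ep^2)$ satisfies $0\le u\le M:=CS$ on $B(p,1)$, and $\int_{B_\ep}(\ddb u)^2$ is a universal positive number.

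Let $T$ be a smooth closed nonnegative $(1,1)$-form, and let $\chi$ be a Lipschitz function with compact support in $B(p,1)$. Integration by parts and the Cauchy--Schwarz inequality give
$$\int\chi^2\,\ddb(u+M)^2\wedge T\le2\int\chi^2\,i\partial u\wedge\bar\partial u\wedge T+2\int(u+M)^2\,i\partial\chi\wedge\bar\partial\chi\wedge T.$$
Since $\ddb(u+M)^2=2(u+M)\ddb u+2i\partial u\wedge\bar\partial u$, we deduce that
$$\int\chi^2\,\ddb u\wedge T\le CM\int|\nabla\chi|^2\,\om_g\wedge T.$$
Use this first with $T=\ddb u$ and then with $T=\om_g$, each time taking $\chi$ to be a function of the distance to $p$. We find
$$c\le\int_{B(p,1/4)}(\ddb u)^2\le CM\int_{B(p,1/2)}\ddb u\wedge\om_g\le CM^2\Vol B(p,1).\qedhere$$
\end{proof}

\subsection{Energy and local covers}\label{sec:covers}

We use the $\ep$-regularity theorem of Cheeger and Tian, which needs no volume bound.

\begin{thm}[{\cite[Theorem 0.8]{CT}}]\label{thm:CT}
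There are $\ep_0,C>0$ such that if $B(x,r)$ is a relatively compact ball in a Ricci-flat $4$-manifold and $\int_{B(x,r)}|\Rm|^2\le\ep_0$, then $|\Rm|\le Cr^{-2}$ on $B(x,r/2)$.
\end{thm}

On domains in $\R^4$ the energy is automatically bounded.

\begin{lemma}\label{lem:energy}
There is a universal $E_0$ such that if $g$ is Ricci-flat and $B(p,100r)\Subset U$, then $\int_{B(p,r)}|\Rm|^2\le E_0$.
\end{lemma}

Bounds of this kind, for energy in terms of topology, are due to Ozuch \cite{Oz} in the setting of complete Ricci-flat $4$-manifolds. We need a local statement, so the appendix contains a proof, which runs along the same lines as his.

Since there is no lower bound on the injectivity radius, we work on local covers. Suppose that $g$ is Ricci-flat and $|\Rm|\le\rho^{-2}$ on $B(x,\rho)\Subset U$. Then $\exp_x$ is a local diffeomorphism on the ball $\tilde B_{\rho/2}\subset T_xU$. After scaling to $\rho=1$, the pulled-back metric is uniformly equivalent to the Euclidean metric and has universal $C^k$ bounds for all $k$. Following Cheeger and Gromov \cite{CG}, we \emph{mollify} a function $f$ by forming
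$$y\mapsto\int_{T_yU}f(\exp_yv)\,\kappa(|v|)\,dv,$$
where $\kappa(|v|)$ is a standard mollifier whose radius is a small fixed multiple of $\rho$. This operation commutes with lifting by $\exp_x$. On the local cover it is an integral operator whose kernel has universal $C^k$ bounds.

\subsection{Decay of the volume ratio}

The main step says that a small volume ratio cannot stay nearly constant over many scales. The idea that it would then force a conical annulus comes from \cite{CC} and \cite{CT}. To exclude collapsed cones, we use the following consequence of a theorem of Crisp and Hillman \cite{CH}:
\begin{equation}\label{CH}
\text{\it only finitely many spherical space forms $S^3/\Gamma$ embed in $S^4$.}
\end{equation}

\begin{lemma}\label{lem:decay}
There are $\Lambda>1$ and $v\in(0,1)$ such that if $g$ is Ricci-flat, $B(p,100\Lambda r)\Subset U$ and $\Theta(r)<v$, then $\Theta(\Lambda r)\le\frac12\Theta(r)$.
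\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples, whose index we suppress, with $\Lambda\to\infty$, $\Theta(r)\to0$ and $\Theta(\Lambda r)>\Theta(r)/2$. The energy of $B(p,\Lambda r)$ is at most $E_0$, and $[r,\Lambda r]$ contains more and more disjoint intervals of the form $(s,100s)$. By the pigeonhole principle, we can therefore rescale so that $B(p,1000)\Subset U$ and
\begin{equation}\label{pigeon}
\int_{\{1/10<d<10\}}|\Rm|^2\to0,\qquad\frac{\Theta(10)}{\Theta(1/10)}\to1,\qquad\Theta(1/10)\to0,
\end{equation}
where $d=d(p,\cdot)$. By Theorem \ref{thm:CT}, there is a fixed $\sigma\in(0,1/100)$ such that $|\Rm|\le(10\sigma)^{-2}$ on $\{1/4\le d\le8\}$.

\emph{Step 1: the Laplacian comparison is almost an equality.} The measure $\mu=8-\Delta d^2$ is nonnegative. Choose $0\le\zeta\in C_c^\infty(1/10,10)$ equal to $1$ on $[1/4,8]$. Then
$$\int\zeta(d)\,d\mu=\int\big(8\zeta(d)+2d\,\zeta'(d)\big)=-\int\big(2s^5\zeta'(s)\big)'\,\Theta(s)\,ds.$$
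The last integral vanishes when $\Theta$ is constant, so \eqref{pigeon} gives $\mu(\{1/4\le d\le8\})=o(\Theta(1))$.

Take any sequence of points $x$ with $1/2\le d(x)\le4$, and let $\pi=\exp_x$. Suppose that a point of $B(x,\sigma)$ has $N$ preimages in $\tilde B_\sigma$. By lifting paths, every point of $B(x,\sigma)$ then has at least $N$ preimages in $\tilde B_{3\sigma}$, so $N\Vol B(x,\sigma)\le C$. Also $\Vol B(x,\sigma)\ge c\,\Theta(1)$ by Bishop--Gromov. Hence the lifted measure $\tilde\mu=8-\Delta(d^2\circ\pi)$ satisfies
$$\tilde\mu(\tilde B_\sigma)\le C\,\frac{\mu(B(x,\sigma))}{\Vol B(x,\sigma)}\to0.$$

\emph{Step 2: the local covers converge to pieces of a flat cone.} Along a subsequence, the metrics on $\tilde B_\sigma$ converge smoothly to a Ricci-flat metric $g_\infty$, and $d^2\circ\pi$ converges uniformly to a function $f>0$. By Step 1, $\Delta f=8$ weakly, so $f$ is smooth. The function $\sqrt f$ is $1$-Lipschitz, and it decreases at unit rate along some geodesic from each point, because the same holds for $d\circ\pi$. Thus $|\nabla f|^2=4f$. Bochner's formula gives $|\nabla^2f|^2=16=(\Delta f)^2/4$, and so
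$$\nabla^2f=2g_\infty.$$
It follows that $\Rm(\cdot,\cdot)\nabla f=0$. The curvature tensor is then a Ricci-flat curvature tensor on the three-dimensional space $(\nabla f)^\perp$, so it vanishes.

Let $h$ be the mollification of $d^2$ at radius $\sigma/10$, minus the constant $\int|v|^2\kappa(|v|)\,dv$. Since $f(\exp_yv)=f(y)+df(v)+|v|^2$, the lifts $h\circ\pi$ converge smoothly to $f$ near the origin. The points $x$ were arbitrary, so uniformly on $\{1/2\le d\le4\}$ we have
\begin{equation}\label{cone}
|\Rm|+|h-d^2|+\big||\nabla h|^2-4h\big|+|\nabla^2h-2g|\to0.
\end{equation}

\emph{Step 3: the cone is not collapsed.} Since $U$ is noncompact, $d$ takes every value in $[1/2,4]$. By \eqref{cone}, for each $\tau\in[1,2]$ the level set $\{h=\tau^2\}$ in this annulus is eventually a nonempty closed embedded hypersurface. Its sectional curvatures tend uniformly to $\tau^{-2}$, by the Gauss equation. Let $\Sigma$ be one of its components. By Hamilton's theorem \cite{Ham}, $\Sigma$ is diffeomorphic to a spherical space form. It lies in $\R^4$, so $|\pi_1(\Sigma)|\le C$ by \eqref{CH}.

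Klingenberg's injectivity radius estimate bounds the volume of the universal cover of $\Sigma$ from below, so $\Sigma$ has volume at least $c$. The coarea formula now gives $\Vol B(p,4)\ge c$, which contradicts \eqref{pigeon}.
\end{proof}

\subsection{Proof of Theorem \ref{ellthm}}

The noncollapsed case is a familiar blow-up argument, as in \cite{And}.

\begin{lemma}\label{lem:noncollapsed}
Let $g$ be as in Theorem \ref{ellthm}, and let $v$ be as in Lemma \ref{lem:decay}. If $B(p,100r)\Subset U$ and $\Theta(r)\ge v$, then $|\Rm|(p)\le Cr^{-2}$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $r=1$. Maximise $(1-d(p,x))^2|\Rm|(x)$ over $B(p,1)$, and rescale so that $|\Rm|=1$ at the maximum point. By Bishop--Gromov and Lemma \ref{lem:energy}, a subsequence converges smoothly to a complete nonflat Ricci-flat manifold with Euclidean volume growth and finite energy. The limit is hyperk\"ahler, because $dz^1\wedge dz^2$ is parallel for each $g$.

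By \cite{BKN} the limit is asymptotically locally Euclidean. By \cite{Kr} it is diffeomorphic to the minimal resolution of $\C^2/\Gamma$ for a nontrivial finite group $\Gamma\subset SU(2)$. It therefore contains an embedded sphere of self-intersection $-2$. A neighbourhood of this sphere embeds in some $U\subset\R^4$, which is impossible.
\end{proof}

To prove the theorem, scale so that $r=1$, and set $r_k=\Lambda^{-k}/100$. Since $\Theta(r_k)\to\pi^2/2$, there is a least $k\ge0$ with $\Theta(r_k)\ge v$. If $k\ge1$, then Lemma \ref{lem:decay}, applied at $r_1,\dots,r_{k-1}$, gives
$$2^{k-1}\Theta(1)\le2^{k-1}\Theta(r_0)\le\Theta(r_{k-1})<1.$$
In all cases $r_k\ge c\,\Theta(1)^{\log_2\Lambda}$. Lemma \ref{lem:noncollapsed} at radius $r_k$ proves the first estimate with $A_0=2\log_2\Lambda$. The second follows from Lemma \ref{lem:volume}. \qed

\section{The interior estimate for the flow}\label{sec:local}

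We now prove Theorem \ref{localthm}. Let $F=\log\det(g_{j\bar k})$, so that $0\le F\le nS$ and $\Ric=-\ddb F$.

\subsection{Gradient and scalar curvature bounds}

The next argument is a local version of the one introduced by Perelman \cite{SeT} and developed in \cite{ST1,ST2}. We keep track of the dependence on $S$.

\begin{lemma}\label{lem:scalar}
On $\overline{B_{1/2}}\times[1/2,1]$ we have $|\nabla F|^2+|R|\le C(n)S^2$.
\end{lemma}

\begin{proof}
We have the standard identities
$$\Box F=0,\qquad\Box|\nabla F|^2=-|\nabla\nabla F|^2-|\Ric|^2,\qquad\Box R=|\Ric|^2.$$
Because $g\ge g_E$, any fixed space-time cut-off function $\eta$ satisfies $|\nabla\eta|+|\Box\eta|\le C$.

First take $\eta$ with compact support in $B_1\times(0,1]$ and equal to $1$ on $P=B_{3/4}\times[1/4,1]$. The second derivative terms absorb the cross term in $\Box(\eta^2|\nabla F|^2)$, leaving $\Box(\eta^2|\nabla F|^2)\le C|\nabla F|^2$. As $\Box F^2=-2|\nabla F|^2$, the maximum principle applies to $\eta^2|\nabla F|^2+CF^2$. Hence $|\nabla F|^2\le CS^2$ on $P$.

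Next let $Q$ be either $R+2|\nabla F|^2$ or $-R$. In both cases, on $P$,
$$\Box Q\le-|\Ric|^2\le-\frac{R^2}n\le-\frac{Q^2}{2n}+CS^4.$$
Take a new $\eta$, supported in $P$ and equal to $1$ on $\overline{B_{1/2}}\times[1/2,1]$. At a positive maximum of $\eta^2Q$ we have $0\le\eta^2\Box Q+CQ$, so $\eta^2Q\le CS^2$.
\end{proof}

\subsection{The curvature tensor in complex dimension two}

\emph{Step 1: choice of a point.} Let $b(z,t)=\min\{1/2-|z|,\sqrt{t-1/2}\}$. Let $D$ be the maximum of $b^2|\Rm|$ on $\overline{B_{1/2}}\times[1/2,1]$, attained at $(p,t_0)$. Then $|\Rm|(0,1)\le4D$. Define $r$ by
$$D=S^2r^{20}.$$
We will prove that $r\le CS^{A_0}$, which gives the theorem with $A=2+20A_0$. We may assume that $r$ exceeds a large universal constant.

Write $K=|\Rm|(p,t_0)\ge D$. Rescale the flow parabolically by $K$, moving $t_0$ to time $0$, and use the coordinates $w=\sqrt K(z-p)$. The bounds $g_E\le g\le e^Sg_E$ and the function $F$ are unchanged. By the choice of $(p,t_0)$ and Lemma \ref{lem:scalar}, on $\{|w|\le\sqrt D/2\}\times[-D/2,0]$ we have
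$$|\Rm|\le4,\qquad|\nabla F|\le CS/\sqrt K\le Cr^{-10}.$$
From now on $g$ denotes the metric at time $0$, so that $|\Rm|(p)=1$. The ball $B(p,100r)$ is relatively compact in $\{|w|<\sqrt D/4\}$, where Shi's local estimates \cite{Shi} bound all derivatives of curvature. As in Section \ref{sec:covers}, we therefore have local covers of a fixed radius with uniform $C^k$ bounds. We measure H\"older norms on these covers, where the interior Schauder estimates hold with universal constants.

\emph{Step 2: the volume form is almost constant.} On the cover centred at $x$, the function $F-F(x)$ is of size $Cr^{-10}$. It is also bounded in $C^6$, because $\Delta F=-R$. By interpolation its $C^3$ norm is at most $Cr^{-5}$. Moreover $|F-F(p)|\le Cr^{-9}$ on $B(p,50r)$. Thus on that ball
\begin{equation}\label{smallF}
|\Ric|\le Cr^{-5},\qquad\|e^{F(p)-F}-1\|_{C^{2,1/2}}\le Cr^{-5}.
\end{equation}

\emph{Step 3: correction to a Ricci-flat metric.} Choose a smooth domain $\Omega$ with $B(p,4r)\subset\Omega\subset B(p,5r)$. Let $Gh$ be the solution of $\Delta(Gh)=h$ in $\Omega$ with zero boundary values. Pick $q$ with $d(p,q)=10r$, and let $d_q=d(q,\cdot)$. By \eqref{smallF} and Laplacian comparison, $\Delta d_q\le C/r$ weakly on $\Omega$. For a large fixed $N$, the function $r^2(d_q/r)^{-N}$ therefore has Laplacian at least $c$ on $\Omega$, and it is bounded by $r^2$. Using it as a barrier gives $\sup|Gh|\le Cr^2\sup|h|$. By the Schauder estimates,
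\begin{equation}\label{green}
\|\ddb Gh\|_{C^{2,1/2}(B(p,3r))}\le Cr^2\|h\|_{C^{2,1/2}}.
\end{equation}

By mollification, choose a cut-off function $\chi$ with bounded derivatives, supported in $B(p,2r)$ and equal to $1$ on $B(p,r)$. On the space of $C^{2,1/2}$ functions supported in $\overline{B(p,2r)}$, consider the map
$$h\mapsto\chi\left(e^{F(p)-F}-1-\frac{(\ddb Gh)^2}{\om_g^2}\right).$$
On the ball of radius $r^{-9/2}$ in this space, \eqref{green} shows that the quadratic term has norm at most $Cr^{-5}$ and Lipschitz constant at most $Cr^{-1/2}$. By \eqref{smallF}, the map is a contraction of that ball. Let $h$ be its fixed point, and set $\om'=\om_g+\ddb Gh$. On $B(p,r)$ we have $\|\om'-\om_g\|_{C^2}\le Cr^{-5/2}$ and
$$(\om')^2=(1+h)\,\om_g^2+(\ddb Gh)^2=e^{F(p)-F}\om_g^2=e^{F(p)}\om_E^2.$$

So $\om'$ is a K\"ahler metric of constant determinant on $B(p,r)$, and it is smooth by elliptic regularity. It satisfies $\om_E\le2\om'\le e^{S+2}\om_E$, and its curvature at $p$ has norm at least $1/2$. Theorem \ref{ellthm}, applied to $2\om'$ with radius $r/2$, gives $1\le Cr^{-2}S^{2A_0}$. This completes the proof of Theorem \ref{localthm}. \qed

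\section{Curvature lower bounds}\label{sec:lower}

We first find small smooth perturbations of an arbitrary K\"ahler form that produce large curvature at one time. Then we superpose infinitely many of them.

\subsection{A family of perturbations}

Fix a K\"ahler form $\om$ on $X$ and a nonempty open set $V\subset X$. Choose a coordinate ball $B_1\subset V$, and a cut-off function $0\le\chi\le1$ supported in $B_{1/2}$ and equal to $1$ on $B_{1/4}$. In this section $c$ and $C$ may depend on these choices, while $c_n$ and $C_n$ depend only on $n$.

Let $a>0$ be small, and let $0<\ep\le a^4$. Define a holomorphic map $\Phi:B_1\to\C^M$ by
$$\Phi=\frac z\ep\quad\text{if }n=1,\qquad\Phi=\frac1\ep\Big(f,\ (z_jz_kz_l)_{j,k,l}\Big)\quad\text{if }n\ge3,\quad\text{where }f=\sum_jz_j^2.$$
For $n\geq 3$, this choice is motivated by the degeneration of $\C^n\cong\{f=\ep w\}$ to $\{f=0\}\times\C$. That degeneration also underlies the nonflat Calabi--Yau metrics on $\C^n$ of \cite{Li,Sz,CR}, but we will not need those metrics. Set
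$$Q=\ep^2(1+|\Phi|^2),\qquad\psi=a\chi\log Q,\qquad\hat\om=\om+\ddb\psi.$$
Then
\begin{equation}\label{psi}
2a\log\ep\le\psi\le0,\qquad\|\psi\|_{L^1}\le Ca,\qquad|d\psi|\le Ca/\ep.
\end{equation}

Outside $B_{1/4}$ we have $\hat\om\to\om$ smoothly as $a\to0$. On $B_{1/4}$, the form $\hat\om=\om+a\Phi^*\om_{FS}$ is induced by the graph embedding into $(X,\om)\times(\C P^M,a\om_{FS})$. Bisectional curvature decreases on passing to a complex submanifold. So for small $a$, the form $\hat\om$ is K\"ahler, with bisectional curvature at most $C_n/a$. Let $\om_t$ be the flow from $\hat\om$. By (F4) and comparison with the ODE $\sigma'=C_n\sigma^2/a$, $\sigma(0)=n$,
\begin{equation}\label{schwarz}
\om_t\ge\frac{\hat\om}{2n}\qquad\text{for }0\le t\le t_1:=c_na.
\end{equation}
We fix this $c_n$ so that also $c_n\le1/(n+1)$.

\subsection{Dimension at least three}

\begin{lemma}\label{lem:high}
If $n\ge3$ and $a$ is small, then
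$$K:=\max_{X\times[t_1/2,t_1]}|\Rm|\ \ge\ c\,a\,\ep^{-2/9}-a^{-1}.$$
\end{lemma}

\begin{proof}
We bound the Hessian of the holomorphic function $w=f/\ep$ at the origin from below and from above.

Here $Q=\ep^2+|f|^2+|z|^6$, so $|z|^2\le Q^{1/3}$. Hence on $B_{1/4}$,
$$\ddb\log Q\le\frac{i\partial f\wedge\overline{\partial f}}{Q}+CQ^{-1/3}\om_E.$$
The first term on the right has rank one and norm at most $CQ^{-2/3}$. With $\gamma=(n+1)/3$, it follows that $(2\om+\ddb\log Q)^n\le CQ^{-\gamma}\om^n$ on $B_{1/4}$. Elsewhere $\chi\log Q$ has uniformly bounded derivatives. Since $0\le a-\gamma t\le1$ for $t\le t_1$, the function $(a-\gamma t)\chi\log Q+Ct$ is an upper barrier for \eqref{cma} with initial value $\psi$. By (F2), $\dot\vph_t\le-\gamma\chi\log Q+C$. In particular
$$\det(g_{j\bar k})(0,t_1)\le C\ep^{-2\gamma}.$$

At the origin $dw=0$, so $\nabla\nabla w=(2/\ep)\sum_jdz_j\otimes dz_j$ there, whatever the metric. In a unitary frame, the determinant of this bilinear form has modulus $(2/\ep)^n/\det(g_{j\bar k})$. Therefore
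\begin{equation}\label{hesslower}
|\nabla\nabla w|(0,t_1)\ge c\,\ep^{-1+2\gamma/n}=c\,\ep^{-(n-2)/(3n)}\ge c\,\ep^{-1/9}.
\end{equation}

For the upper bound we work on $W=\{|\Phi|\le1\}$, which is a compact subset of $B_{1/4}$. By \eqref{schwarz}, $|\nabla w|^2\le|\nabla\Phi|^2\le C_n/a$ on $W\times[0,t_1]$. Choose a cut-off function $\eta$ of $|\Phi|^2$ and $t/t_1$ that vanishes near the parabolic boundary of $W\times[t_1/2,t_1]$ and equals $1$ at $(0,t_1)$. Then $|\nabla\eta|^2+|\Box\eta|\le C_n/a$.

Because $\Box w=0$, the Hessian $H=\nabla\nabla w$ solves the Lichnerowicz heat equation. Thus
$$\Box|\nabla w|^2=-|H|^2,\qquad\Box|H|^2\le-|\nabla H|^2-|\bar\nabla H|^2+C_nK|H|^2.$$
It follows that $\eta^2|H|^2+C_n(K+a^{-1})|\nabla w|^2$ is a subsolution for suitable $C_n$. Hence $|H|^2(0,t_1)\le C_n(K+a^{-1})/a$, and comparison with \eqref{hesslower} proves the lemma.
\end{proof}

\subsection{Dimension one}

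\begin{lemma}\label{lem:one}
Let $n=1$, and let $t_*>0$ be small. If $a$ is small enough, then at some time $t\in(t_1,t_*)$ we have $\max_XR\ge c_0|\log\ep|^2/t$, where $c_0>0$ is universal.
\end{lemma}

\begin{proof}
Write $\om_t=u\,i\,dz\wedge d\bar z$, so that $u_t=(\log u)_{z\bar z}=-Ru$, and let $\ell=|\log\ep|$. On the annulus $\ep^{3/4}<|z|<\ep^{1/4}$, let $h$ be the complete hyperbolic conformal factor with $(\log h)_{z\bar z}=h$. It satisfies $|z|^2h\ge2\pi^2/\ell^2$, with equality on $|z|=\sqrt\ep$. Initially $|z|^2u\le C\sqrt\ep\le a/\ell^2$ on this annulus, because $a\ge\ep^{1/4}$. The maximum principle gives $u\le(a+t)h$, so
$$u\le M(t):=\frac{2\pi^2(a+t)}{\ell^2\ep}\qquad\text{on }\partial D,\quad\text{where } D=\{|z|\le\sqrt\ep\}.$$
By \eqref{schwarz}, $u(0,t_1)\ge a/(2\ep^2)>eM(t_1)$. On the other hand, $u(\cdot,t_*)$ stays bounded as $a\to0$ by (F3), while $M(t_*)\to\infty$. So $\max_Du=eM(t)$ at some time $t\in(t_1,t_*)$.

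At that time let $K=\max\{0,\max_DR\}$. Then $\log u+KeM|z|^2$ is subharmonic on $D$, and the maximum principle yields $1\le KeM\ep$. Since $t\geq t_1=c_1a$, this is the claim.
\end{proof}

\subsection{Proofs of Theorem \ref{highthm} and the sharpness in Proposition \ref{scalarprop}}

We make two choices of $\ep$. In both, $-2\le\psi\le0$ for small $a$. Also, the time $t$ given by Lemma \ref{lem:high} or Lemma \ref{lem:one} is at least $c_na/2$, and it can be made as small as we like.

If $\ep=e^{-1/a}$ and $a$ is small, then at that time
$$\max|\Rm|>e^{1/(5a)}\ge e^{c_n/(10t)}\quad(n\ge3),\qquad\max R>\tfrac12c_0c_1^2\,t^{-3}\quad(n=1).$$
If instead $\ep=a^N$, where $N=5(k+1)$ and $k\geq1$, then for small $a$
$$\max|\Rm|>t^{-k}\quad(n\ge3),\qquad\max R>c_0|\log t|^2/t\quad(n=1).$$
In the second case, \eqref{psi} and interpolation give $\|\psi\|_{C^\alpha}\to0$ as $a\to0$, where $\alpha=1/(2N)$. None of the four lower bounds involves $\om$ or $V$.

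Fix one of these cases, and choose disjoint nonempty open sets $V_1,V_2,\ldots\subset X$. Inductively, apply the construction in $V_j$ to the K\"ahler form $\om+\ddb(\psi_1+\dots+\psi_{j-1})$. This gives a function $\psi_j$ and a time $t_j<1/j$, smaller than the previous ones, at which the flow from $\psi_1+\dots+\psi_j$ satisfies the relevant strict inequality. By (F3), the inequality persists for all bounded $\om$-psh potentials within some $L^1$ distance $\delta_j>0$ of this sum.

By taking $a$ small enough at each stage, we arrange that $\sum_{i>j}\|\psi_i\|_{L^1}<\delta_j$ for all $j$. In the H\"older case we also arrange that $\|\psi_j\|_{C^\alpha}\le2^{-j}$. The sum $\vph_0=\sum_j\psi_j$ is a decreasing limit of $\om$-psh functions, and it takes values in $[-2,0]$ because the supports are disjoint. So it is a bounded, respectively H\"older continuous, $\om$-psh function whose flow satisfies the required inequality at every $t_j$.

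This proves Theorem \ref{highthm}, and the sharpness in Proposition \ref{scalarprop} for $n=1$. For larger $n$, take the product of the one-dimensional example with a flat torus. \qed

\appendix
\section{Appendix: Proofs of Lemmas}

\subsection{Proof of Lemma \ref{lem:cusp}}

We adapt a subsolution from \cite{GZ}. Let $b$ and $\psi$ be as in the definition of cusp singularities. Choose $\alpha>0$ with $e^{-\alpha\psi}\in L^2$, and choose smooth $\om$-psh functions $\psi_k\downarrow\psi$. By Yau's theorem, there are smooth $\om$-psh functions $u_k$ and constants $c_k$ with
$$(\om+\ddb u_k)^n=c_ke^{-\alpha\psi_k}\om^n,\qquad\sup u_k=0.$$
The numbers $\log c_k$ are bounded, and the $u_k$ are uniformly bounded by Ko\l odziej's estimate \cite{Kol}. Fix a small $t$, and for $s\in[0,t]$ set
$$\Psi_s=\alpha(t-s)\psi_k+su_k+n(s\log s-s)+s\log c_k.$$
Then $\theta_s+\ddb\Psi_s\ge s(\om+\ddb u_k)$ and $\dot\Psi_s\le\log(s^nc_ke^{-\alpha\psi_k})$. So $\Psi$ is a subsolution of \eqref{cma}, with $\Psi_0=\alpha t\psi_k$ and $\Psi_t\ge-C$.

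The inequality $\log y\le\delta y-\log\delta$, with $\delta=\alpha t/b$, gives $\vph_0\ge\alpha t\psi-C|\log t|$. By compactness, any smooth approximant $\phi\ge\vph_0$ therefore satisfies $\phi\ge\alpha t\psi_k-C|\log t|-1$ for large $k$. The comparison principle and (F1) give $\vph_t\ge-C|\log t|$, and (F1) also bounds $\vph_t$ from above. \qed

\subsection{Proof of Lemma \ref{lem:energy}}\label{app:energy}

We will show that if $B(p,20)\Subset U$, then
\begin{equation}\label{sublinear}
\int_{B(p,1)}|\Rm|^2\le C(1+E)^{3/4},\qquad\text{where }E=\int_{B(p,6)}|\Rm|^2.
\end{equation}
To see that this suffices, suppose that $B(p,100r)\Subset U$ and that $B(p,r)$ has energy greater than $E_0$. If some ball of radius $r/2$ centred in $B(p,6r)$ has energy greater than $E_0$, replace $B(p,r)$ by that ball, and repeat. The centres move a total distance at most $12r$, and the process stops because $g$ is smooth. For the final ball $B(p',r')$, Bishop--Gromov shows that $B(p',6r')$ is covered by $C$ balls of energy at most $E_0$. Then \eqref{sublinear}, rescaled, gives $E_0\le C(1+E_0)^{3/4}$, which is false for large $E_0$.

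\emph{Step 1: a covering.} Let $d=d(p,\cdot)$. On $B(p,10)$ define the $1$-Lipschitz function
$$\rho(x)=\sup\{s\le1:|\Rm|\le s^{-2}\text{ on }B(x,s)\}.$$
Choose a maximal family of points $x_i\in B(p,5)$ for which the balls $B(x_i,\rho_i/1000)$ are disjoint, where $\rho_i=\rho(x_i)$. The family is finite, and the balls $D_i=B(x_i,\rho_i/100)$ cover $B(p,5)$. By Bishop--Gromov, each ball $D_i'=B(x_i,\rho_i/20)$ meets at most $C$ others.

Let $N_j$ be the number of indices with $2^{-j-1}<\rho_i\le2^{-j}$. Bishop--Gromov gives $N_j\le C16^j$. By Theorem \ref{thm:CT}, there is a universal $L$ such that $B(x_i,L\rho_i)$ has energy at least $\ep_0$ whenever $\rho_i\le1/L$. For fixed $j$ these balls have bounded overlap. Hence $N_j\le C\min\{16^j,1+E\}$ for all $j$, and $\sum_i\rho_i\le C(1+E)^{3/4}$. By averaging, we can fix $s\in[2,3]$ such that
\begin{equation}\label{count}
I=\{i:|d(x_i)-s|\le\rho_i\}\qquad\text{satisfies}\qquad|I|\le C(1+E)^{3/4}.
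\end{equation}

\emph{Step 2: a good domain.} This is the chopping construction of \cite{CG,CT}. By mollification, choose $0\le\beta_i\le1$, supported in $D_i'$ and equal to $1$ on $D_i$, with $|\nabla^k\beta_i|\le C_k\rho_i^{-k}$. On $B(p,5)$ consider
$$f=\frac{\sum_i\beta_i\,(d(x_i)-s)}{\sum_i\beta_i}+\sum_{i\in I}e_i\rho_i\beta_i.$$
If the constants $e_i$ are smaller in modulus than a universal number, then
$$|f-(d-s)|\le\rho/10,\qquad|\nabla^kf|\le C_k\rho^{1-k}\quad(k\ge1).$$
We claim that they can be chosen so that, for a universal $\delta>0$,
\begin{equation}\label{transverse}
|f|/\rho+|\nabla f|\ge\delta\qquad\text{on }D_i,\text{ for all }i\in I.
\end{equation}

For $i\in I$, lift $f/\rho_i$ by $\exp_{x_i}$ and rescale to $\rho_i=1$. All such lifts lie in a fixed family of functions on $\tilde B_{1/50}$ that is precompact in $C^\infty$. Sard's theorem and compactness give the following. For each $\eta>0$ there is $\delta(\eta)>0$ such that each $\phi$ in the family admits a constant $|e|\le\eta$ with $|\phi+e|+|\nabla\phi|\ge\delta(\eta)$ on $\tilde B_{1/100}$.

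Divide $I$ into at most $C$ classes, within each of which the balls $D_i'$ are disjoint. Starting with all $e_i=0$, treat the classes in turn. For each class, use the preceding statement to choose $|e_i|\le\eta$ so that \eqref{transverse} holds on its balls. Take $\eta$ so small that the constants obtained for the earlier classes are at most halved. The number of stages is bounded, so this proves the claim.

Let $\Omega=\{f\le0\}$ and $\Sigma=\{f=0\}$. Then $\Omega$ is compact, $B(p,1)\subset\Omega\subset B(p,4)$, and $\Sigma\subset\bigcup_{i\in I}D_i$. By \eqref{transverse}, $\Sigma=\partial\Omega$ is smooth, with $|\II|\le C/\rho$ and $|\Rm_\Sigma|\le C/\rho^2$. Apply the implicit function theorem on the local covers. It shows that each $\Sigma\cap D_i$ is covered by at most $C$ connected subsets of $\Sigma$, each of volume at most $C\rho_i^3$ and of diameter in $\Sigma$ at most $\rho_i/10$. Such a subset lies in the intrinsic ball $B_\Sigma(y,\rho(y)/4)$ about any of its points $y$. Writing $V(y)$ for the volume of that ball, we conclude that
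\begin{equation}\label{sigma}
b_0(\Sigma)+\int_\Sigma\rho^{-3}+\int_\Sigma V^{-1}\le C|I|.
\end{equation}

\emph{Step 3: topology.} A harmonic $1$-form $\xi$ on $\Sigma$ satisfies $\Delta|\xi|^2\ge-C\rho^{-2}|\xi|^2$. The mean value inequality \cite{LS} gives $|\xi(y)|^2\le CV(y)^{-1}\int_\Sigma|\xi|^2$. We now use P.~Li's dimension count. An $L^2$-orthonormal basis $\xi_k$ of harmonic $1$-forms can be rotated so that at most three of its members are nonzero at a given point. Therefore $\sum_k|\xi_k|^2\le C/V$, and integrating gives $b_1(\Sigma)\le C|I|$.

Since $\Omega\subset S^4$, the Mayer--Vietoris sequence shows that $H_2(\Sigma)\to H_2(\Omega)$ is onto. Thus $b_2(\Omega)\le b_2(\Sigma)=b_1(\Sigma)$, and
$$\chi(\Omega)\le b_0(\Omega)+b_2(\Omega)\le b_0(\Sigma)+b_1(\Sigma)\le C|I|.$$
For a Ricci-flat metric, the Chern--Gauss--Bonnet formula and \eqref{sigma} now give
$$c\int_\Omega|\Rm|^2\le\chi(\Omega)+C\int_\Sigma\big(|\II|^3+|\Rm||\II|\big)\le C|I|.$$
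Together with \eqref{count}, this proves \eqref{sublinear}. \qed

\end{document}
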